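\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry,parskip,hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\sVec}{sVec}
\DeclareMathOperator{\id}{Id}
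\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Finite braided tensor categories and the 16-fold way}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $16$-fold way for all finite braided tensor categories with M\"uger center $\sVec$, semisimple or not, over any algebraically closed field of characteristic different from $2$. Such a category has exactly $16$ minimal non-degenerate extensions, and a Gauss sum tells them apart. A ribbon structure extends to all $16$ if the fermion has twist $-1$, and to exactly $4$ otherwise. In particular, every super-modular category has a minimal modular extension, with no unitarity assumption.
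\end{abstract}

\maketitle

\section{Introduction}

The anyons of a fermionic topological phase form a braided category $\cB$ whose only non-trivial transparent simple object is a fermion $f$. To gauge the fermion parity is to embed $\cB$ in a non-degenerate category of twice its dimension. Bruillard, Galindo, Hagge, Ng, Plavnik, Rowell and Wang \cite{16} conjectured that a unitary super-modular category always has exactly $16$ such minimal extensions, as Kitaev \cite{K} had found for $\sVec$. Assuming that one extension exists, they obtained $16$ Witt classes, and Lan, Kong and Wen \cite{LKW} obtained exactly $16$ extensions. The problem makes sense without unitarity, and also without semisimplicity, which fails in logarithmic conformal field theory and in modular representation theory.

Johnson-Freyd and Reutter \cite{JR} proved that minimal non-degenerate extensions exist when $\cB$ is a fusion category in characteristic zero, and deduced that minimal \emph{modular} extensions exist when $\cB$ is pseudo-unitary. Their proof rests on a count of self-dual simple objects, and uses both semisimplicity and the characteristic. They left open whether an arbitrary super-modular category has a minimal modular extension \cite[\S1.3]{JR}, a question going back to M\"uger \cite{M}. The existence of minimal non-degenerate extensions for non-semisimple $\cB$ is posed as an open problem by D\'ecoppet and Stroi\'nski \cite[\S1.2]{DS}.

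We answer both questions. Let $\cB$ be any finite braided tensor category with M\"uger center $\sVec$, over an algebraically closed field of characteristic $\neq 2$. (In characteristic $2$ a fermion cannot be told from a boson.) We prove that $\cB$ has a minimal non-degenerate extension (Theorem \ref{existence}), that it has exactly $16$, and that a Gauss sum is a complete invariant of them (Theorem \ref{sixteen}). If $\cB$ has a ribbon structure $\theta$, then $\theta$ extends to all $16$ when $\theta_f=-1$, and to exactly $4$ when $\theta_f=1$ (Theorem \ref{ribbon}). The last statement is new already for fusion categories over $\mathbb{C}$.

Our main tool is a non-vanishing theorem for Gauss sums over projective objects, which requires no pivotal structure (Theorem \ref{nonvanishing}). These sums generalize the Gauss--Frobenius--Perron sums of \cite[\S6]{DGNO}. If $\cB$ had no minimal extension, it would have a $\Z_4$-graded extension with a transparent fermion in degree $2$. Duality would make the Gauss sums in degrees $1$ and $3$ equal, while that fermion would make them opposite, and this contradicts the non-vanishing theorem.

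The rest of the strategy comes from \cite{JR}: we look for the twisted sector among braided module categories inside the Drinfeld center, and apply the extension theory of Davydov and Nikshych \cite{DN}. In place of semisimplicity we use the theorem of Coulembier, Stroi\'nski and Zorman \cite{CSZ} that simple algebras are exact. A related first step is indicated in \cite{DS}, where it is observed that $\cB$ gives rise to a braided fusion $2$-category.

Section 2 collects basic facts about fermions, and section 3 treats Gauss sums. In section 4 we construct the twisted sector. The $16$-fold way is proved in section 5, and ribbon structures are the subject of section 6.

\section{Fermions in finite tensor categories}

We work over an algebraically closed field $k$ of characteristic $\neq2$. Tensor categories are finite and strict, and we follow the conventions of \cite{EGNO}; thus $\ev_X:X^*\ot X\to\one$ and $\coev_X:\one\to X\ot X^*$. We write $\Gr(\cA)$ for the Grothendieck ring, $\Irr(\cA)$ for the set of classes of simple objects, and $P_X$ for the projective cover of $X$. The category $\cA$ is \emph{unimodular} if $P_\one$ has socle $\one$. In that case $\dim\Hom(\one,P)=\dim\Hom(P,\one)$ for all projective $P$.

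Let $\overline{\Z}\subset\mathbb{C}$ be the ring of algebraic integers. We fix a ring homomorphism $\overline{\Z}[1/2]\to k$, and use it to regard Frobenius--Perron dimensions and complex roots of unity as elements of $k$ when needed.

\subsection{Standard facts}

In a braided category $\cC$ we put $c^2_{X,Y}=c_{Y,X}c_{X,Y}$, and we denote the centralizer of $\cK$ by $C_\cC(\cK)$. Objects of the M\"uger center $C_\cC(\cC)$ are \emph{transparent}, and $\cC$ is \emph{non-degenerate} if they are all multiples of $\one$. We will use the following results.

\begin{itemize}
\item[(F1)] Projective objects are injective, and form a tensor ideal closed under duality. A surjective tensor functor $F:\cA\to\cA'$ preserves projectives, and each object of $\cA'$ is a quotient of some $F(P)$. Moreover $F(R_\cA)=\frac{\FP\cA}{\FP\cA'}R_{\cA'}$, where $R_\cA=\sum_{X\in\Irr(\cA)}\FP(X)[P_X]$. A fully faithful tensor functor between categories of equal dimension is an equivalence \cite[Ch.~6]{EGNO}.
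\item[(F2)] The center $\cZ(\cA)$ is non-degenerate and unimodular, of dimension $\FP(\cA)^2$ \cite{ENO1,EGNO}. For a tensor subcategory $\cK$ of a non-degenerate $\cC$, we have $\FP(\cK)\FP(C_\cC(\cK))=\FP(\cC)$ and $C_\cC(C_\cC(\cK))=\cK$ \cite[\S4]{Sh}.
\item[(F3)] If $\cA=\bigoplus_g\cA_g$ is faithfully graded by an abelian group, each $\cA_g$ is an invertible $\cA_0$-bimodule category, and right multiplication gives equivalences $\cA_{h-g}\cong\Fun_{\cA_0}(\cA_g,\cA_h)$ \cite{ENO2,DN}. Hence a tensor automorphism of $\id_\cA$ which is trivial on $\cA_0$ is given by a character of the group.
\end{itemize}

Suppose that $z$ is a transparent invertible object of order $2^r$ with $c_{z,z}=1$. Then $\bigoplus_j z^j$ is a separable commutative algebra. Its modules form a braided category whose dimension is smaller by a factor $2^r$, and the free module functor is braided and surjective. We call this de-equivariantization \emph{condensing $z$}.

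\subsection{Minimal extensions}

\begin{definition}
\begin{enumerate}
\item A \emph{fermion} is an object $f$ with $f\ot f\cong\one$ and $c_{f,f}=-1$.
\item A braided category $\cB$ is \emph{slightly degenerate} if its M\"uger center is the category $\la f\ra\cong\sVec$ of direct sums of $\one$ and a fermion $f$.
\item A \emph{minimal (non-degenerate) extension} of such a $\cB$ is a non-degenerate $\cC\supset\cB$ with $C_\cC(\cB)=\la f\ra$, or equivalently with $\FP(\cC)=2\FP(\cB)$. Two extensions are \emph{equivalent} if there is a braided equivalence between them whose restriction to $\cB$ is isomorphic to the identity tensor functor.
\end{enumerate}
\end{definition}

From now on $\cB$ is slightly degenerate with transparent fermion $f$. Any braided category containing $f$ is $\Z_2$-graded by the eigenvalues $\pm1$ of $c^2_{f,-}$. We call the two components \emph{even} and \emph{odd}.

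\begin{lemma}\label{graded}
A braided category $\cC\supset\cB$ is a minimal extension if and only if its even part $\cC_0$ is $\cB$ and its odd part $\cC_1$ is non-zero.
\end{lemma}
\begin{proof}
If $\cC$ is minimal, then $\cC_0=C_\cC(\la f\ra)=\cB$ by (F2), and $\cC\ne\cB$. Conversely, an object centralizing $\cB$ is even, so it lies in $\la f\ra$. Since $\cC_1\neq0$, the object $f$ is not transparent in $\cC$.
\end{proof}

In particular, $P_\one$ is the same object in $\cB$ and in $\cC$. So $\cC$ is semisimple whenever $\cB$ is.

\begin{example}\label{kitaev}
Let $\cS_\nu$, $\nu\in\Z_{16}$, be Kitaev's unitary extensions of $\sVec=\la e\ra$ \cite{K}, so that $\cS_\nu$ has multiplicative central charge $\exp(2\pi i\nu/16)$. For $\nu$ odd it is an Ising category. For $\nu$ even it is pointed, with group $\Z_2\times\Z_2$ if $4\mid\nu$ and $\Z_4$ otherwise. The structure constants lie in $\overline{\Z}[1/2]$, so they define extensions of $\sVec$ over $k$, which we also call $\cS_\nu$.

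Given a minimal extension $\cC$ of $\cB$ and $\cS=\cS_\nu$, put $\cE=(\cC_0\bt\cS_{\rm even})\oplus(\cC_1\bt\cS_{\rm odd})$. The object $f\bt e$ is transparent in $\cE$ and has trivial self-braiding. Condensing it gives a category $\cC\odot\cS$, whose even part is identified with $\cB$ by sending $X$ to the free module on $X\bt\one$. By Lemma \ref{graded}, $\cC\odot\cS$ is a minimal extension of $\cB$. This is the construction of \cite{16,LKW}.
\end{example}

\subsection{The Drinfeld center}

Let $\cB_\pm\subset\cZ=\cZ(\cB)$ consist of the objects $X_+=(X,c_{X,-})$ and $X_-=(X,c_{-,X}^{-1})$ respectively. These subcategories centralize each other and are closed under subquotients, and $\cB_+\cap\cB_-=\la f\ra$. Write $\cZ=\cZ_0\oplus\cZ_1$ for the grading defined by $f$. Non-degeneracy gives $\cZ_1\neq0$.

\begin{lemma}\label{center}
\begin{enumerate}
\item If $P,Q\in\cB$ are projective, then $P_+\ot Q_-$ is projective in $\cZ$. Every object of $\cZ_0$ is a quotient of such an object.
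\item For $X,Y,X',Y'\in\cB$, the space $\Hom_\cZ(X_+\ot Y_-,X'_+\ot Y'_-)$ is isomorphic to
\[
\bigl(\Hom(X,X')\ot\Hom(Y,Y')\bigr)\oplus\bigl(\Hom(X,f\ot X')\ot\Hom(Y,f\ot Y')\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1): By (F2), $\cB_+$ and $\cB_-$ are each other's centralizers. The subcategory they generate therefore has centralizer $\la f\ra$, so it is $\cZ_0$. Apply (F1) to $\cB\bt\cB^{\rm rev}\to\cZ_0$.

(2): The space equals $\Hom_\cZ(U_+,V_-)$ with $U=X'^*\ot X$ and $V=Y'\ot Y^*$. The image of a morphism $U_+\to V_-$ lies in the semisimple category $\cB_+\cap\cB_-$. So the space is $\bigoplus_{a=\one,f}\Hom(U,a)\ot\Hom(a,V)$.
\end{proof}

\section{Gauss sums}

\subsection{Projective objects}

Let $\cA$ be a tensor category. The socle $\alpha$ of $P_\one$ is invertible \cite[\S6.4]{EGNO}. Fix non-zero maps $\eta:\alpha\to P_\one$ and $\eps:P_\one\to\one$. The next pairing is familiar from the theory of modified traces \cite{GKP}.

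\begin{lemma}\label{pairing}
There are non-degenerate pairings $\la\,,\ra:\Hom(\alpha,P)\times\Hom(P,\one)\to k$, for $P$ projective, with $\la\eta,\eps\ra=1$, which are natural: $\la ha,b\ra=\la a,bh\ra$ for each morphism $h$ of projectives. Any natural family of pairings is a multiple of this one.
\end{lemma}
\begin{proof}
Write $a=\tilde a\eta$ and $b=\eps\tilde b$, using that $P$ is injective and projective. The algebra $\End(P_\one)$ is local, so $\tilde b\tilde a$ acts on the socle and on the top of $P_\one$ by the same scalar $t$. Thus $\tilde ba=t\eta$ and $b\tilde a=t\eps$. So $\la a,b\ra:=t$ is independent of both choices, and it is natural. If $P\not\cong P_\one$ is indecomposable, both spaces vanish, and non-degeneracy follows. Finally, a natural family takes on $(a,b)$ the value it takes on $(\eta,b\tilde a)=(\eta,t\eps)$.
\end{proof}

For an object $X$ of a braided category, put
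\[
b_X=\ev_Xc_{X,X^*}:X\ot X^*\to\one,\qquad t(X)=b_X\coev_X\in k.
\]
If $v$ is invertible then $t(v)=c_{v,v}^{-1}$. If $X$ is a simple object of a ribbon category then $t(X)=\theta_X^{-1}\dim(X)$.

\begin{definition}
Let $\cD$ be braided and unimodular. For $P$ projective, put $\tau(P)=\la\coev_P,b_P\ra$. For a ring homomorphism $d:\Gr(\cD)\to k$, the \emph{Gauss sum} is
\[
G_d(\cD)=\sum_{X\in\Irr(\cD)}d(X)\,\tau(P_X).
\]
We write $G(\cD)$ when $d=\FP$.
\end{definition}

By naturality, $\tau$ is additive and depends only on the isomorphism class of $P$, not on the choice of a dual. Changing $\eta$ or $\eps$ rescales it. In a semisimple category we take $\eta=\eps=\id$, so that $\tau=t$.

The Drinfeld isomorphism $u_X:X\to X^{**}$ satisfies $b_X=\ev_{X^*}(u_X\ot1)$ and $u_X\ot u_Y=u_{X\ot Y}c^2_{X,Y}$ \cite[\S8.9]{EGNO}. Suppose that $c^2_{X,Y}$ is a scalar $m$. Then $b_{X\ot Y}=m^{-1}b_X(1\ot b_Y\ot1)$. Putting $\beta=1_X\ot c_{X^*,Y\ot Y^*}$, we obtain
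\begin{equation}\label{product}
\coev_{X\ot Y}=\beta(\coev_X\ot\coev_Y),\qquad b_{X\ot Y}\,\beta=m^{-1}\,b_X\ot b_Y.
\end{equation}
In particular $t(X\ot Y)=m^{-1}t(X)t(Y)$.

\begin{lemma}\label{tau}
Let $\cD$ be braided and unimodular, and let $P$ be projective.
\begin{enumerate}
\item If $c^2_{X,P}$ is a scalar $m$, then $\tau(X\ot P)=m^{-1}t(X)\tau(P)$.
\item For simple $X$, we have $\tau(P_{X^*})=\tau(P_X)$ and $t(X^*)=t(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from \eqref{product} and naturality.

(2): The maps $b_P$ and $c_{P^*,P}^{-1}\coev_P$ exhibit $P$ as a left dual of $P^*$. Using this dual,
\[
\tau(P^*)=\la c_{P^*,P}^{-1}\coev_P,\ b_P\,c_{P^*,P}\ra=\tau(P).
\]
The same computation applies to $t$. For any $Y$, unimodularity and $Y^{**}\cong Y$ give
\[
\dim\Hom(P,Y)=\dim\Hom(Y^*\ot P,\one)=\dim\Hom(\one,Y^*\ot P)=\dim\Hom(Y,P).
\]
So $P_X$ has socle $X$, and $P_X^*\cong P_{X^*}$.
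\end{proof}

\subsection{Induced objects}

Let $I:\cA\to\cZ(\cA)$ be left adjoint to the forgetful functor, with unit $\iota:V\to I(V)$. It preserves projectives. For spherical fusion categories, the next result is the formula of \cite{NS} for the first Frobenius--Schur indicator.

\begin{proposition}\label{induced}
For every tensor category $\cA$ there is $\kappa\in k^\times$ such that $\tau(I(V))=\kappa\dim\Hom(V,\one)$ for all projective $V\in\cA$.
\end{proposition}
\begin{proof}
We first express the pairing of $\cZ(\cA)$ through that of $\cA$. Let $\gamma$ be the half-braiding of $I(V)$. The description $I(V)=\int^XX^*\ot V\ot X$ (see \cite[\S2]{Sh}) says that
\[
\lambda\mapsto\bigl((1_X\ot\lambda)\gamma_X(\iota\ot1_X)\bigr)_X
\]
is a bijection from $\Hom_\cA(I(V),W)$ to the natural transformations $V\ot X\to X\ot W$. Both functors of $X$ are exact, so such a transformation may be prescribed on projective $X$. For projective $X$, choose dual bases $\eta_j\in\Hom(\alpha,X)$ and $\eps_j\in\Hom(X,\one)$. Define $\lambda_W:I(\alpha\ot W)\to W$ by
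\begin{equation}\label{lambda}
(1_X\ot\lambda_W)\gamma_X(\iota\ot1_X)=\sum_j\eta_j\ot1_W\ot\eps_j .
\end{equation}
The right side is natural in $X$ by Lemma \ref{pairing}, and $\lambda_W$ is natural in $W$.

For $Z\in\cZ(\cA)$, the projection formula identifies $I(\alpha\ot W\ot Z)$ with $I(\alpha\ot W)\ot Z$, and $\iota$ with $\iota\ot1_Z$. It also identifies $\lambda_{W\ot Z}$ with $\lambda_W\ot1_Z$. Indeed, the latter satisfies \eqref{lambda}, because the half-braiding of $Z$ is natural with respect to $\eps_j$.

For $V=\alpha\ot W$ projective, and morphisms $a:\one\to I(V)$ and $b:I(V)\to\one$ in $\cZ(\cA)$, put
\[
\{a,b\}=\la1_\alpha\ot\lambda_Wa,\ b\iota\ra_\cA .
\]
Both $\{\,,\}$ and $\la\,,\ra_{\cZ(\cA)}$ are natural for morphisms of the form $I(h)$. Every $b$ equals $b_0I(h)$ for some $h:V\to P_\one$, where $b_0$ is adjoint to $\eps$. So both pairings are determined by their values on $\Hom(\one,I(P_\one))\times\{b_0\}$. As $\cZ(\cA)$ is unimodular, this $\Hom$ space is one-dimensional, and $\la-,b_0\ra_{\cZ(\cA)}\ne0$. Hence $\{\,,\}=\kappa'\la\,,\ra_{\cZ(\cA)}$ for some $\kappa'\in k$ independent of $V$.

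Now let $Z=I(V)$ and $\lambda=\lambda_W$, and view $Z\ot Z^*$ as $I(\alpha\ot W\ot Z^*)$. We have $(\lambda\ot1)\coev_Z=(1\ot\lambda^*)\coev_W$ and $\ev_Z(\lambda^*\ot1)=\ev_W(1\ot\lambda)$. Taking dual bases for $X=W^*$, we compute
\begin{align*}
\{\coev_Z,b_Z\}
&=\la1_\alpha\ot\coev_W,\ \ev_Z\gamma_{Z^*}(\iota\ot\lambda^*)\ra\\
&=\la1_\alpha\ot\coev_W,\ \ev_W(1\ot\lambda)\gamma_{W^*}(\iota\ot1)\ra\\
&=\sum_j\la1_\alpha\ot\coev_W,\ (\ev_W(\eta_j\ot1_W))\ot\eps_j\ra
=\sum_j\la\eta_j,\eps_j\ra .
\end{align*}
The last step is naturality and the zigzag identity. The sum is $\dim\Hom(\alpha,W^*)=\dim\Hom(V,\one)$. So $\kappa'\tau(I(V))=\dim\Hom(V,\one)$, and $V=P_\one$ shows that $\kappa'\neq0$.
\end{proof}

\subsection{Non-vanishing}

\begin{theorem}\label{nonvanishing}
Let $\cD$ be slightly degenerate with transparent fermion $\psi$. Suppose that $\cD$ has a grading in which $\psi$ has non-trivial degree. Then $\cD$ is unimodular, and $G_d(\cD)\neq0$ for every ring homomorphism $d:\Gr(\cD)\to k$ with $d(\psi)=-1$.
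\end{theorem}
\begin{proof}
We apply Lemma \ref{center} to $\cZ=\cZ(\cD)$, and write $P_{X,Y}=(P_X)_+\ot(P_Y)_-$. Because of the grading, $\psi$ is not a composition factor of $P_\one$, and $\psi\ot X\not\cong X$ for simple $X$. Since $\cZ$ is unimodular,
\[
(\dim\Hom(\one,P_\one))^2=\dim\Hom(\one,P_{\one,\one})=\dim\Hom(P_{\one,\one},\one)=1 .
\]
So $\cD$ is unimodular.

For simple $X,Y,X',Y'$, the space $\Hom(P_{X',Y'},X_+\ot Y_-)$ vanishes unless $(X',Y')$ is $(X,Y)$ or $(\psi\ot X,\psi\ot Y)$. In these two cases it is one-dimensional and spanned by an epimorphism. Every non-zero object of $\cZ_0$ receives a non-zero map from some $P_{X',Y'}$. It follows that $X_+\ot Y_-$ is simple. The $P_{X,Y}$ are filtered by such objects, so every simple object of $\cZ_0$ has this form, for exactly two pairs $(X,Y)$. Its projective cover is $P_{X,Y}$.

For $Z\in\cZ$, let $d(Z)$ be the value of $d$ on the underlying object. For simple $Z$, the multiplicity of $P_Z$ in $I(P_X)$ is the multiplicity of $X$ as a composition factor of $Z$. So Proposition \ref{induced} gives
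\[
G_d(\cZ)=\sum_{X\in\Irr(\cD)}d(X)\tau(I(P_X))=\kappa\neq0 .
\]
On $\Irr(\cZ_1)$, tensoring with $\psi$ changes the sign of $d(Z)$. It preserves $\tau(P_Z)$, by Lemma \ref{tau}(1) with $m=t(\psi)=-1$. Thus $\cZ_1$ contributes zero, and
\[
\kappa=\frac12\sum_{X,Y}d(X)d(Y)\tau(P_{X,Y}).
\]

Fix $Y$ and put $Q=(P_Y)_-$. The pairings $(a,b)\mapsto\la a_+\ot\coev_Q,\,b_+\ot b_Q\ra_\cZ$ on projectives of $\cD$ are natural, so they equal $\kappa_Y\la\,,\ra_\cD$ for some $\kappa_Y\in k$. By \eqref{product}, $\tau(P_{X,Y})=\kappa_Y\tau(P_X)$. Therefore $\kappa=\frac12G_d(\cD)\sum_Yd(Y)\kappa_Y$, and $G_d(\cD)\ne0$.
\end{proof}

\begin{corollary}\label{nondeg}
A non-degenerate $\cC$ is unimodular, and $G_d(\cC)\neq0$ for every ring homomorphism $d:\Gr(\cC)\to k$.
\end{corollary}
\begin{proof}
Extend $d$ to $\cD=\cC\bt\sVec$ by $d(\psi)=-1$. Then $G_d(\cD)=2G_d(\cC)$.
\end{proof}

The next corollary will replace the Klein bottle computation of \cite{JR}.

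\begin{corollary}\label{boson}
Let $\cD$ be a $\Z_4$-graded braided category with $\cD_0=\cB$. Suppose that its M\"uger center consists of the direct sums of $\one$ and an invertible object $\psi$ of degree $2$. Then $c_{\psi,\psi}=1$.
\end{corollary}
\begin{proof}
Otherwise $\psi$ is a fermion, and Theorem \ref{nonvanishing} applies to $d(X)=i^{\deg X}\FP(X)$. It gives $\sum_ji^jG_j\neq0$, where $G_j=\sum_{X\in\Irr(\cD_j)}\FP(X)\tau(P_X)$. Now use Lemma \ref{tau}. Tensoring with $f$ gives $G_0=-G_0$. Tensoring with $\psi$ gives $G_2=-G_0$ and $G_3=-G_1$. Duality gives $G_3=G_1$. So every $G_j$ vanishes, a contradiction.
\end{proof}

\section{The twisted sector}

\subsection{Braided module categories}

A \emph{braided module} over $\cB$ is a finite module category $\cM$ with natural automorphisms $\sigma_{X,m}$ of $X\ot m$ satisfying the identities of a double braiding. Omitting identity factors, these are $\sigma_{\one,m}=\id$ and
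\begin{equation}\label{brmod}
\sigma_{X,Y\ot m}=c_{Y,X}\,\sigma_{X,m}\,c_{X,Y},\qquad
\sigma_{X\ot Y,m}=\sigma_{Y,m}\,c_{Y,X}\,\sigma_{X,m}\,c_{Y,X}^{-1}.
\end{equation}

We recall the following from \cite[\S\S1, 2, 4, 5, 8]{DN}. Braided modules form the center of the monoidal $2$-category of $\cB$-module categories. A braided module $\cM$ is invertible if and only if the tensor functor
\[
L:\cB\to\End_\cB(\cM),\qquad X\mapsto X\ot-,
\]
is an equivalence, and then $\cM$ is exact and indecomposable. The invertible braided modules form a braided $2$-categorical group $\mathbf{Pic}_{br}(\cB)$. We write $\pi_0$ for its group of classes of objects. Its other homotopy groups are $\pi_1=\{\one,f\}$ and $\pi_2=k^\times$. The self-braiding of objects defines a quadratic function $Q:\pi_0\to\pi_1$. The Whitehead product $[\cM,f]$ is the scalar $\sigma_{f,-}=\pm1$. It defines a homomorphism $\pi_0\to\{\pm1\}$, according to which we call $\cM$ \emph{even} or \emph{odd}.

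\begin{theorem}[\cite{DN}]\label{DN}
Let $\Gamma$ be a finite abelian group. Equivalence classes of faithfully $\Gamma$-graded braided categories $\cD$ with $\cD_0=\cB$ correspond to classes of braided monoidal $2$-functors $\Gamma\to\mathbf{Pic}_{br}(\cB)$, $g\mapsto(\cD_g,c^2)$. These are obtained in two steps.
\begin{enumerate}
\item A homomorphism $\phi:\Gamma\to\pi_0$ lifts to a braided functor $F$ into the $1$-truncation if and only if $Q\phi$ is trivial. The lifts form a torsor over $H^2_{br}(\Gamma,\pi_1)$.
\item $F$ lifts to a braided $2$-functor if and only if a class $o_4(F)\in H^4_{br}(\Gamma,k^\times)$, compatible with pullback in $\Gamma$, vanishes. The lifts form a torsor over a quotient of $H^3_{br}(\Gamma,k^\times)$.
\end{enumerate}
\end{theorem}

Here $H^*_{br}$ is Eilenberg--Mac\,Lane cohomology. By \cite[\S2.1]{DN}, $H^2_{br}(\Z_2,\Z_2)\cong\Z_2$, $H^3_{br}(\Z_2,k^\times)\cong\Z_4$, and there is a natural exact sequence
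\begin{equation}\label{EM}
0\to\Hom(\Gamma[2],k^\times)\to H^4_{br}(\Gamma,k^\times)\to\Ext(\Gamma,\Hom(\Gamma,k^\times)),
\end{equation}
where $\Gamma[2]$ is the subgroup of elements of order at most $2$.

\subsection{Odd and even modules}

For fusion categories in characteristic zero, the three results of this subsection are in \cite{JR}.

\begin{proposition}\label{odd}
There is an odd invertible braided module.
\end{proposition}
\begin{proof}
The category $\cZ_1\subset\cZ(\cB)$ is a non-zero braided module over $\cB=\cB_+$, with $\sigma=c^2$ and $\sigma_{f,-}=-1$. As a module category, it consists of the modules over some algebra in $\cB$ \cite[\S7.10]{EGNO}. The modules over a simple quotient of this algebra form a full module subcategory $\cM$, which inherits $\sigma$. Simple algebras are exact \cite[Theorem 7.1]{CSZ}, so $\cM$ is exact and indecomposable. Hence $\End_\cB(\cM)$ is a tensor category of dimension $\FP(\cB)$ \cite[Ch.~7]{EGNO}. By (F1), it suffices to prove that $L$ is fully faithful.

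Let $A\in\cB$ be the image of $\id_\cM$ under the right adjoint of $L$, with counit $h_m:A\ot m\to m$. Being a morphism of module functors, $h$ satisfies $h_{Y\ot m}=(1_Y\ot h_m)c_{A,Y}$. By rigidity, $g\mapsto(1_Y\ot h)L(g)$ is a bijection
\begin{equation}\label{adj}
\Hom(W,Y\ot A)\to\Hom(L(W),L(Y)).
\end{equation}
Naturality of $\sigma$, \eqref{brmod} and naturality of $h$ give
\begin{align*}
\sigma_{Y,m}(1_Y\ot h_m)&=(1_Y\ot h_m)\,c_{A,Y}(1_A\ot\sigma_{Y,m})c_{Y,A}\\
&=h_{Y\ot m}(1_A\ot\sigma_{Y,m})c_{Y,A}
=\sigma_{Y,m}(1_Y\ot h_m)\,c^2_{Y,A}.
\end{align*}
By \eqref{adj}, $c^2_{Y,A}=\id$. So $A\in\la f\ra$.

A non-zero morphism $g:L(f)\to\id_\cM$ would be an isomorphism. Naturality with respect to $g_m$ would give $g_{f\ot m}=1_f\ot g_m$, while compatibility with the action would give $g_{f\ot m}=(1_f\ot g_m)c_{f,f}=-1_f\ot g_m$. So $\Hom(f,A)=0$. Since $\Hom(\one,A)=\End(\id_\cM)=k$, we get $A=\one$. Now \eqref{adj} says that $L$ is fully faithful.
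\end{proof}

\begin{proposition}\label{even}
An even invertible braided module $\cN$ contains a simple object $n$ with $\sigma_{-,n}=\id$. Its internal endomorphism algebra is either $\one$ or the Clifford algebra $\one\oplus f$. There are at most two classes of even invertible braided modules, and at most two classes of odd ones.
\end{proposition}
\begin{proof}
Choose $0\neq n_0\in\cN$. Since $\cN$ is exact, $H=\uHom(n_0,-):\cN\to\cB$ is an exact module functor. Regard $H(\sigma_{Y,m})$ as an automorphism of $Y\ot H(m)$. The second identity in \eqref{brmod} says that $H(\sigma_{Y,m})c_{Y,H(m)}^{-1}$ is a half-braiding on $H(m)$. Thus $H$ lifts to $\cZ(\cB)$, and $c^2_{Y_+,H(m)}=H(\sigma_{Y,m})$. The first identity says that $H(X\ot m)\cong X_+\ot H(m)$ in $\cZ(\cB)$.

As $\cN$ is even, $H(n_0)\in\cZ_0$. By Lemma \ref{center} there is a non-zero map $P_+\ot P'_-\to H(n_0)$. It gives a non-zero map $P'_-\to H(m)$, where $m={}^*P\ot n_0$, and the image of this map centralizes $\cB_+$. Let $T$ be a projective generator of $\cB$, and let $K$ be the kernel of the map $m\to{}^*T\ot T\ot m$ adjoint to $\sigma_{T,m}-\id$. By exactness, $H(K)$ contains the image of $P'_-$, so $K\neq0$. We have $\sigma_{T,K}=\id$, hence $\sigma_{-,K}=\id$. Take for $n$ a simple subobject of $K$.

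Let $A=\uHom(n,n)$, with evaluation $h:A\ot n\to n$. Naturality of $\sigma$ and \eqref{brmod} give $(1_Y\ot h)c^2_{Y,A}=1_Y\ot h$. By the universal property of $Y\ot A=\uHom(n,Y\ot n)$, the object $A$ is transparent. Now $\Hom(\one,A)=k$, and $\Hom(f,A)=\Hom(f\ot n,n)$ is zero or spanned by an isomorphism. So $A$ is $\one$ or the Clifford algebra.

The module category $\cN$ consists of the $A$-modules in $\cB$. Each object is a quotient of some $X\ot n$, and $\sigma_{Y,X\ot n}=c^2_{Y,X}$, so $A$ determines $\sigma$ as well. This bounds the number of even classes. The odd classes form a coset of the even ones.
\end{proof}

\begin{lemma}\label{Q}
If $\cM$ is an odd invertible braided module, then $Q(\cM)=\one$.
\end{lemma}
\begin{proof}
Let $q=Q(\cM)$. We show that $[\cM,q]=1$, which excludes $q=f$. Topologically, this is the classical relation $[\iota_2,\eta_2]=0$ in $\pi_4(S^2)$.

Write $R$ for the braiding $1$-cells, and fix an isomorphism $R_{\cM,\cM}\cong q\bt\id$. Pseudonaturality of $R$ in its two arguments gives two $2$-cells $\id_\cM\bt\, q\Rightarrow q\bt\id_\cM$, whose ratio is $[\cM,q]$. Using one of them, we identify both $R_{12}$ and $R_{23}$ with $q\bt\id$ on $\cM\bt\cM\bt\cM$. By an axiom of braided monoidal $2$-categories, the two Yang--Baxter cells
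\begin{gather*}
R_{12}(R_{23}R_{12})\cong R_{12}R_{\cM,\cM\bt\cM}\cong R_{\cM,\cM\bt\cM}R_{23}\cong(R_{23}R_{12})R_{23},\\
(R_{12}R_{23})R_{12}\cong R_{\cM\bt\cM,\cM}R_{12}\cong R_{23}R_{\cM\bt\cM,\cM}\cong R_{23}(R_{12}R_{23})
\end{gather*}
are equal. View them as automorphisms of $q^{\ot3}\bt\id$. In each line the outer cells are a hexagon cell and its inverse, and they cancel. The middle cell moves one copy of $q$ past the other two, contributing $c_{q,q}^{\pm2}=1$. It also moves that copy past $\cM$, by pseudonaturality in the second argument in the first line, and in the first argument in the second line. So the two lines differ by the factor $[\cM,q]$.
\end{proof}

\section{The 16-fold way}

\subsection{Existence}

\begin{theorem}\label{existence}
Every slightly degenerate finite braided tensor category $\cB$ over an algebraically closed field of characteristic $\neq2$ has a minimal non-degenerate extension.
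\end{theorem}
\begin{proof}
We build a large cyclic extension and then condense it.

\emph{Step 1.} Let $\cM$ be as in Proposition \ref{odd}. Its square is even, so its order in $\pi_0$ divides $4$ by Proposition \ref{even}. Define $\phi:\Z_4\to\pi_0$ by $\phi(1)=\cM$. By Lemma \ref{Q}, $Q\phi(j)=Q(\cM)^{j^2}$ is trivial, so $\phi$ has a lift $F$ as in Theorem \ref{DN}(1).

Pullback along $\Z_{16}\to\Z_4$ kills the last term of \eqref{EM}, and pullback along $\Z_{32}\to\Z_{16}$ kills the first. So $o_4(F)$ becomes trivial on $\Z_{32}$. We obtain a faithfully $\Z_{32}$-graded braided category $\cD'$ with $\cD'_0=\cB$, such that $c^2_{f,-}=(-1)^j$ on $\cD'_j$.

\emph{Step 2.} By Proposition \ref{even}, $\cD'_2$ contains a simple object $n$ centralizing $\cB$, and $n\ot n^*=\uHom(n,n)$ is $\one$ or $\one\oplus f$. In the second case $t(n)\neq0$, since $\coev_n$ and $b_n$ are non-zero maps to and from $\one\oplus f$. But in that case $f\ot n\cong n$, so $t(n)=-t(n)$ by \eqref{product}, a contradiction. Hence $n$ is invertible.

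By (F3), $c^2_{n,-}=\zeta^j$ on $\cD'_j$ for some $\zeta$ with $\zeta^{32}=1$. Choose $\xi$ with $\xi^4=\zeta^{-1}$, and give $\mathrm{Vec}_{\Z_{128}}$ the braiding $c_{[j],[l]}=\xi^{jl}$. In the subcategory
\[
\cD''=\bigoplus_{j\in\Z_{128}}\cD'_{j\bmod32}\bt[j]\ \subset\ \cD'\bt\mathrm{Vec}_{\Z_{128}},
\]
the object $z=n\bt[2]$ is transparent. The trivial component is still $\cB$, and $c^2_{f,-}$ is still $(-1)^j$ in degree $j$.

\emph{Step 3.} Since $f$ is not transparent in $\cD''$, the transparent objects of degree $0$ are multiples of $\one$. Thus $z$ has order $64$. As $c_{z,z}=\pm1$, we may condense $z^2$. The result is a $\Z_4$-graded braided category $\cD$, and the free module functor identifies $\cD''_j$ with $\cD_j$ for $0\leq j\leq3$.

The image $\psi$ of $z$ is transparent, of order $2$ and degree $2$. Transparent objects of $\cD$ centralize $f$, so they lie in $\cD_0\oplus\cD_2=\cB\oplus(\psi\ot\cB)$. They are therefore direct sums of $\one$ and $\psi$. By Corollary \ref{boson}, $c_{\psi,\psi}=1$. Condensing $\psi$ gives a braided category with even part $\cB$ and non-zero odd part. It is a minimal extension by Lemma \ref{graded}.
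\end{proof}

\subsection{Counting the extensions}

By Theorem \ref{existence} and Corollary \ref{nondeg}, $\cB$ is unimodular. Fix $\eta$ and $\eps$ in $\cB$, and use them for every minimal extension $\cC$. Then $G(\cC)\in k^\times$ depends only on the equivalence class of the extension. Let $\omega\in k$ be the image of $\exp(-2\pi i/16)$. It has order $16$, because $\omega^8=-1\neq1$.

\begin{theorem}\label{sixteen}
The category $\cB$ has exactly $16$ minimal non-degenerate extensions up to equivalence. If $\cC$ is one of them, they are the $\cC\odot\cS_\nu$ with $\nu\in\Z_{16}$, and
\[
G(\cC\odot\cS_\nu)=\omega^\nu G(\cC)\neq0 .
\]
In particular, two minimal extensions are equivalent if and only if their Gauss sums agree.
\end{theorem}
\begin{proof}
By Lemma \ref{graded} and Theorem \ref{DN}, a minimal extension comes from a braided $2$-functor on $\Z_2$ with $\phi(1)$ odd. There are at most $2$ choices of $\phi$ by Proposition \ref{even}. Each has at most $2$ lifts $F$, and each $F$ has at most $4$ lifts. So there are at most $16$ extensions (compare \cite[\S1.2]{JR}).

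It remains to prove the formula. Let $\Phi:\cE\to\cC\odot\cS_\nu$ be the free module functor of Example \ref{kitaev}. It is braided, preserves projectives and restricts to the identity on $\cB\bt\one$. By Lemma \ref{pairing} it preserves the pairing, and hence $\tau$. By (F1), $\Phi(R_\cE)=2R_{\cC\odot\cS_\nu}$. So $G(\cE)=2G(\cC\odot\cS_\nu)$.

By Lemma \ref{tau}(1), $\tau(P\bt Y)=\tau(P)t(Y)$. Tensoring with the fermion shows that the even parts contribute zero to $G(\cC)$ and to $G(\cS_\nu)$. Hence $G(\cE)=G(\cC)G(\cS_\nu)$. Finally, $G(\cS_\nu)$ is the image in $k$ of $\sum_Y\theta_Y^{-1}\dim(Y)^2=2\exp(-2\pi i\nu/16)$.
\end{proof}

\begin{remark}
For $k=\mathbb{C}$ the $16$ extensions are also pairwise Witt inequivalent, as in \cite{16}. Indeed, $\cC\odot\cS_\nu$ is a category of local modules in $\cC\bt\cS_\nu$, so the two are Witt equivalent \cite{SY}. A Witt trivial category is a center $\cZ(\cA)$ \cite[Proposition 5.17]{OU}. If $\cS_\nu\bt\cS_\mu^{\rm rev}\cong\cZ(\cA)$, then $\cA$ is semisimple by (F1), and the central charge forces $\nu=\mu$.
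\end{remark}

\section{Modular closures}

A \emph{twist} on a braided category is an automorphism $\theta$ of the identity functor with $\theta_{X\ot Y}=(\theta_X\ot\theta_Y)c^2_{X,Y}$. It is a \emph{ribbon structure} if $\theta_{X^*}=(\theta_X)^*$. A \emph{modular} category is a non-degenerate ribbon category. In this section $\theta$ is a ribbon structure on $\cB$, so that $\theta_f=\pm1$ and $\dim(f)=-\theta_f$.

\subsection{Extending the twist}

Let $\cC$ be a minimal extension. The maps $(\theta_X\ot1)c^2_{X,x}$ make the identity functor of $\cC_1$ into a $\cB$-module autoequivalence. By (F3) it is isomorphic to $-\ot a$ for an invertible $a\in\cB$, unique up to isomorphism. In other words, there are natural isomorphisms $\vartheta_x:x\to x\ot a$ with
\begin{equation}\label{type}
\vartheta_{X\ot x}=(\theta_X\ot\vartheta_x)c^2_{X,x}\qquad(X\in\cB,\ x\in\cC_1).
\end{equation}
We call $a$ the \emph{type} of $\cC$.

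\begin{lemma}\label{twist}
\begin{enumerate}
\item The type is $\one$ or $f$. If $\theta_f=-1$, it is $\one$.
\item $\theta$ extends to a twist on $\cC$ if and only if the type is $\one$. There are then two extensions, which differ by a sign on $\cC_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): Naturality of $\vartheta$ with respect to $c^2_{X,x}$, together with \eqref{type}, gives
\[
(1\ot\vartheta_x)c^2_{X,x}=(c^2_{X,x}\ot1_a)(1\ot\vartheta_x).
\]
By naturality of $c^2$, the left side is also $c^2_{X,x\ot a}(1\ot\vartheta_x)$. So $c^2_{X,x\ot a}=c^2_{X,x}\ot1_a$, which means that $c^2_{X,a}=\id$. Hence $a\in\{\one,f\}$.

Suppose that $a=f$. Naturality of $\vartheta$ with respect to $\vartheta_x$ gives $\vartheta_{x\ot f}=\vartheta_x\ot1_f$. On the other hand, $c^2_{f,x}=-1$ and $c_{f,x\ot f}=-c_{f,x}\ot1_f$. Therefore
\[
\vartheta_{x\ot f}\,c_{f,x}=(c_{f,x}\ot1_f)\vartheta_{f\ot x}
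=\theta_f\,c_{f,x\ot f}(1_f\ot\vartheta_x)=\theta_f(\vartheta_x\ot1_f)c_{f,x}.
\]
So $\theta_f=1$.

(2): A twist extending $\theta$ satisfies \eqref{type} with $a=\one$. Conversely, let $a=\one$. Put $\theta_x=\vartheta_x$ on $\cC_1$, and for all $x,y\in\cC$ put
\[
K_{x,y}=\theta_{x\ot y}^{-1}(\theta_x\ot\theta_y)c^2_{x,y}.
\]
Naturality gives $c_{x,y}K_{x,y}=K_{y,x}c_{x,y}$ and $K_{x\ot y,w}(K_{x,y}\ot1)=K_{x,y\ot w}(1\ot K_{y,w})$. By \eqref{type} and the first identity, $K_{x,y}=\id$ if $x$ or $y$ is even. The second identity then gives $K_{X\ot x,y}=1_X\ot K_{x,y}$ for even $X$.

By (F3), for odd $x,y$ we therefore have $K_{x,y}=1_x\ot g_y$ with $g_y\in\End(y)$. The first identity becomes $1_x\ot g_y=g_x\ot1_y$. Taking $x$ simple shows that all $g_y$ are the same scalar $g$. Replacing $\vartheta$ by $g^{-1/2}\vartheta$ gives a twist. Two twists differ by a tensor automorphism of the identity, so the last claim follows from (F3).
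\end{proof}

\subsection{The ribbon condition}

Suppose that $\theta$ has been extended to a twist on $\cC$. Then $X\mapsto{}^*(\theta_{X^*})$ is another such extension. So $\theta_{x^*}=\delta\,(\theta_x)^*$ for odd $x$, where $\delta=\delta(\cC)$ is a sign. Both extensions give the same sign, and they are ribbon structures exactly when $\delta=1$.

\begin{theorem}\label{ribbon}
Let $\theta$ be a ribbon structure on $\cB$.
\begin{enumerate}
\item If $\theta_f=-1$, then $\theta$ extends to a ribbon structure on each of the $16$ minimal extensions.
\item If $\theta_f=1$, then it does so on exactly $4$ of them.
\end{enumerate}
Whenever it extends, it does so in exactly two ways. In particular, $(\cB,\theta)$ has a minimal modular extension.
\end{theorem}
\begin{proof}
(1): By Lemma \ref{twist}, $\theta$ extends to a twist on any minimal extension $\cC$. The pivotal structure $u\theta$ has a dimension function $d:\Gr(\cC)\to k$. It is a ring homomorphism, with $d(X)=\theta_Xt(X)$ for simple $X$. By Corollary \ref{nondeg}, $G_d(\cC)\neq0$.

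Since $d(f)=1$, tensoring with $f$ shows that the even objects contribute zero to $G_d(\cC)$. For odd simple $x$, Lemma \ref{tau}(2) gives $d(x^*)\tau(P_{x^*})=\delta\,d(x)\tau(P_x)$. Hence $G_d(\cC)=\delta\,G_d(\cC)$, and $\delta=1$.

(2): Give $\sVec$ the twist $\theta_e=1$. For odd $\nu$, the category $\cS_\nu$ has type $e$. Indeed, its odd simple object $x$ satisfies $e\ot x\cong x$, so \eqref{type} with $a=\one$ would give $\vartheta_x=-\vartheta_x$. For even $\nu$, multiply the standard twist of $\cS_\nu$ by a character $\chi$ of its group of simple objects with $\chi(e)=-1$. This shows that the type is $\one$. For odd simple $x$ it gives $\delta(\cS_\nu)=\chi(x)^{-2}=(-1)^{\nu/2}$.

Let $\vartheta,\vartheta'$ satisfy \eqref{type} for $\cC$ and $\cS_\nu$, with types $a,a'$. Then $\Theta=\vartheta\bt\vartheta'$ satisfies \eqref{type} on the odd part of $\cE$. In particular $\Theta_{(f\bt e)\ot w}=1\ot\Theta_w$. So if $w$ is a module over $\one\oplus(f\bt e)$, then $\Theta_w$ is a module map. It follows that $\cC\odot\cS_\nu$ has type $a\ot a'$, where $e$ is identified with $f$. When both types are trivial, the product of the two twists descends in the same way, and $\delta(\cC\odot\cS_\nu)=\delta(\cC)\delta(\cS_\nu)$.

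Replacing $\cC$ by $\cC\odot\cS_1$ if necessary, we may assume that $\cC$ has type $\one$. Then $\theta$ extends to a ribbon structure on $\cC\odot\cS_\nu$ if and only if $\nu$ is even and $(-1)^{\nu/2}=\delta(\cC)$. By Theorem \ref{sixteen}, this gives exactly $4$ extensions.
\end{proof}

\end{document}
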